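\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=28mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\Q{\mathcal{Q}}
\DeclareMathOperator{\asdim}{asdim}

\begin{document}

\title[Coarse embeddability of free Burnside groups]{Asymptotic dimension and coarse embeddability of free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that free Burnside groups of sufficiently large odd exponent have asymptotic dimension two. In particular, they have Property A, embed coarsely into Hilbert space and satisfy the coarse Baum--Connes conjecture. More generally, if $G$ is a non-elementary torsion-free hyperbolic group, then $G/G^n$ has asymptotic dimension at most $\max\{2,\asdim G\}$ for every large odd $n$. The main tool is a local-to-global principle for the dimension of hyperbolic spaces which requires no bounded geometry.
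\end{abstract}

\maketitle

\section{Introduction}

A metric space \emph{embeds coarsely} into Hilbert space if it admits a map to Hilbert space under which a sequence of distances tends to infinity exactly when the sequence of image distances does. This condition goes back to Gromov \cite{Gro93}. For spaces of bounded geometry it implies the coarse Baum--Connes conjecture \cite{Yu00}, and it is the weakest of three standard conditions \cite{HR00,Yu00}:
\[
\text{finite asymptotic dimension}\ \Longrightarrow\ \text{Property A}\ \Longrightarrow\ \text{coarse embeddability}.
\]
Li, Zhang and Zhu \cite{LZZ26} recently described the last condition in terms of quasi-local couplings, of ghost operators, and of localisation of normal states. Behind such criteria lies the problem of deciding which groups satisfy them.

The basic examples of finitely generated groups which do not are the monsters of Gromov and Osajda \cite{Gro03,Osa20}; see also the discussion in \cite{BCGO26}. They are direct limits of hyperbolic groups, obtained by iterated small cancellation. Every hyperbolic group has finite asymptotic dimension \cite{Gro93,Roe05}, but the monsters show that none of the three conditions need survive in the limit.

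The classical examples of such limits are the \emph{free Burnside groups}
\[
B(m,n)=F_m/F_m^n,
\]
where $F_m$ is free of rank $m\ge2$ and $G^n$ denotes the subgroup of $G$ generated by all $n$-th powers. For odd $n\ge665$ they are infinite \cite{Adi79} and non-amenable \cite{Adi82}. To our knowledge, it was not known whether any infinite free Burnside group embeds coarsely into Hilbert space. The Burnside identity alone cannot decide this, since Coulon and Gruber \cite{CG19} constructed groups of finite exponent which contain expanders. The closest positive result we know is Sledd's theorem \cite{Sle19} that finitely generated $C'(1/6)$ groups have Assouad--Nagata dimension at most two. It does not apply to $B(m,n)$, whose relators satisfy a small cancellation condition only over the group defined by the shorter ones.

In this paper we show that these groups satisfy all three conditions, and we compute their dimension.

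\subsection{Free Burnside groups and periodic quotients}

\begin{introthm}\label{thm:A}
There is $n_0$ such that $\asdim B(m,n)=2$ for every $m\ge2$ and every odd $n\ge n_0$.
\end{introthm}

We know of no earlier example of an infinite finitely generated group of finite exponent with finite asymptotic dimension. For comparison, the first Grigorchuk group, a torsion group of unbounded exponent, has infinite asymptotic dimension \cite{Smi07}.

The upper bound is a special case of the following result. The groups in it are infinite by a theorem of Ol'shanskii \cite{Ols91b}.

\begin{introthm}\label{thm:B}
Let $G$ be a non-elementary torsion-free hyperbolic group. For every sufficiently large odd $n$,
\[
\asdim G/G^n\le\max\{2,\asdim G\}.
\]
\end{introthm}

Taking $G$ with property (T) gives infinite Kazhdan groups of finite exponent and finite asymptotic dimension. We record the analytic consequences, writing $C^*_u$ and $C^*_{uq}$ for the uniform Roe and uniform quasi-local algebras.

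\begin{introcor}\label{cor:C}
Let $\Gamma$ be one of the groups in Theorems~\ref{thm:A} and~\ref{thm:B}.
\begin{enumerate}
\item $\Gamma$ has Property A and embeds coarsely into Hilbert space, and $C^*_r(\Gamma)$ is exact.
\item $\Gamma$ satisfies the coarse Baum--Connes conjecture, and its Baum--Connes assembly map is injective for all separable coefficients.
\item $C^*_u(\Gamma)=C^*_{uq}(\Gamma)$, and every ghost operator in this algebra is compact.
\end{enumerate}
\end{introcor}

We do not make $n_0$ explicit, and we do not treat even exponents.

\subsection{A local-to-global principle}

Write $U\in\D_N(r,D)$ if the metric space $U$ can be coloured with $N+1$ colours so that every monochromatic chain with steps at most $r$ has diameter at most $D$. A non-decreasing function $f:[1,\infty)\to[1,\infty)$ is an \emph{$N$-control function} for $U$ if $U\in\D_N(r,f(r))$ for all $r\ge1$. Thus $\asdim U\le N$ means that $U$ has an $N$-control function.

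\begin{introthm}\label{thm:D}
For every $N\ge2$ there is a constant $A=A(N)$ with the following property. Given $\delta$ and $f$, there are $\rho_*,r_0\ge1$ such that, if $X$ is a geodesic $\delta$-hyperbolic space in which every ball of radius $\rho_*$ has $N$-control function $f$, then
\[
X\in\D_N(r,Ar)\quad\text{for all}\quad r\ge r_0.
\]
\end{introthm}

Two features allow this theorem to be applied infinitely many times in succession. The dimension $N$ in the conclusion is the same as in the hypothesis, and the constant $A$ does not depend on $f$.

\subsection{Ideas of the proofs}

Delzant and Gromov \cite{DG08} and Coulon \cite{Cou14} obtain $G/G^n$ as a limit of groups $G_k$ acting on uniformly hyperbolic spaces $X_k$. Locally, $X_{k+1}$ is a shrunken copy of $X_k$ with two-dimensional cones attached. So the large-scale dimension of $X_k$ controls the local dimension of $X_{k+1}$, and Theorem~\ref{thm:D} converts this into large-scale control on $X_{k+1}$. This bounds all the $X_k$ with the same constants. A second induction, running downwards in $k$, then colours the limit group. Both inductions use the union theorem of Bell and Dranishnikov \cite{BD08} to pass between scales, as do Buyalo and Lebedeva \cite{BL08} for self-similar spaces.

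In Theorem~\ref{thm:D} we pull colourings back along geodesics, as in \cite{Roe05,Mor15}. Done directly, this costs one dimension for the radial direction, and the cost would be paid again for every $k$. We avoid it by showing that spheres have dimension one less than the space. This is a quantitative version of the argument of Bestvina and Mess \cite{BM91}: pushing a sphere inwards moves it off itself, which kills its top-dimensional obstruction class.

The lower bound in Theorem~\ref{thm:A} uses a locally finite $2$-cycle built from the relators $a^n$, $b^n$ and $(ab)^n$. It is in the spirit of the results of \cite{FW07,Gen08} on finitely presented groups.

\subsection*{Organisation}
Section~\ref{sec:pre} collects facts on colourings and states the construction of Delzant--Gromov and Coulon. Theorem~\ref{thm:D} is proved in Section~\ref{sec:ltg}. We apply it to the approximating spaces in Section~\ref{sec:cones} and prove Theorem~\ref{thm:B} in Section~\ref{sec:limit}. Section~\ref{sec:burnside} contains the proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:C}.

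\subsection*{AI use statement}
This paper was written by an AI system and has not been refereed.

\section{Preliminaries}\label{sec:pre}

\subsection{Colourings}

We allow pseudometric spaces throughout. An \emph{$r$-chain} is a finite sequence of points with consecutive distances at most $r$. Given a colouring of $U$, its \emph{$r$-cells} are the classes of the relation of being joined by a monochromatic $r$-chain. Two points of the same colour at distance at most $r$ lie in the same $r$-cell. In this language, $U\in\D_N(r,D)$ means that some colouring $U\to\{0,\dots,N\}$ has all its $r$-cells of diameter at most $D$. This property passes to subsets, and by compactness it holds for $U$ if it holds for all finite subsets of $U$.

The next three lemmas are quantitative forms of standard facts \cite{BD08}.

\begin{lem}\label{lem:union}
If $U_1\in\D_N(r,D_1)$ and $U_2\in\D_N(D_1+2r,D_2)$ are subsets of a common space, then $U_1\cup U_2\in\D_N(r,D_2+2D_1+2r)$. In particular, a union of $l$ sets with $N$-control function $f$ has an $N$-control function depending only on $f$ and $l$.
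\end{lem}

\begin{proof}
Use the second colouring on $U_2$ and the first on $U_1\setminus U_2$. In a monochromatic $r$-chain, each maximal subchain outside $U_2$ has diameter at most $D_1$. Hence the points of the chain in $U_2$ form a monochromatic $(D_1+2r)$-chain. If there are any such points, every other point of the chain is within $D_1+r$ of one of them.
\end{proof}

\begin{lem}\label{lem:patch}
Given $N\ge1$, $f$ and $r\ge1$, there are $r^*\ge3$ and $D^*$ with the following property. Suppose that $U$ has a colouring with $N+1$ colours in which every $r^*$-cell belongs to $\D_N(s,f(s))$ for all $s\in[1,r^*]$. Then $U\in\D_N(r,D^*)$.
\end{lem}

\begin{proof}
Put $E_0=f(r)$, and for $1\le i\le N$ put
\[
s_i=E_{i-1}+2r,\qquad E_i=f(s_i)+2E_{i-1}+2r.
\]
Take $r^*=s_N$ and $D^*=E_N$. For $s\le r^*$, an $s$-chain in a colour class $U_i$ stays in one $r^*$-cell, so $U_i\in\D_N(s,f(s))$. By Lemma~\ref{lem:union} and induction, $U_0\cup\dots\cup U_i\in\D_N(r,E_i)$.
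\end{proof}

Note that $D^*$ does not depend on the diameters of the given cells.

\begin{lem}\label{lem:mult}
Suppose that $U$ is partitioned into sets of diameter at most $D$, and that every closed ball of radius $(N+1)r$ meets at most $N+1$ of them. Then $U\in\D_N(r,D+2Nr)$.
\end{lem}

\begin{proof}
Let $P_i(x)$ be the set of parts meeting the closed ball of radius $ir$ about $x$. There is $i(x)\in\{0,\dots,N\}$ with $P_{i(x)}(x)=P_{i(x)+1}(x)$. Call this set $P(x)$, and give $x$ the colour $|P(x)|-1$. If $d(x,y)\le r$ and $i(x)\le i(y)$, then $P(x)\subseteq P_{i(y)+1}(y)=P(y)$. So $P$ is constant on each $r$-cell, and the cell lies within $Nr$ of a single part.
\end{proof}

\subsection{Hyperbolic spaces and cones}

Given a base point $o$ in a geodesic space, write $|x|=d(o,x)$ and
\[
(x|y)=\tfrac12\bigl(|x|+|y|-d(x,y)\bigr)\ \ge\ |x|-d(x,y).
\]
We call the space \emph{$\delta$-hyperbolic} if, for all $o,x,y$, any two unit speed geodesics from $o$ to $x$ and to $y$ stay within distance $\delta$ up to time $(x|y)$. Other definitions change $\delta$ by a universal factor.

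Fix $\rho>0$. The \emph{cone} $Z(Y)$ over a metric space $(Y,d_Y)$ is $Y\times[0,\rho]$, with $Y\times\{0\}$ collapsed to a point called the \emph{apex}. Its metric is given by
\begin{equation}\label{eq:cone}
\cosh d\bigl((y,t),(y',t')\bigr)=\cosh t\cosh t'-\sinh t\sinh t'\cos\theta,
\end{equation}
where $\theta=\min\{\pi,d_Y(y,y')/\sinh\rho\}$. The \emph{depth} of $(y,t)$ is $\rho-t$.

Let $(X,d)$ be a metric space with a family of subsets $Y$, each carrying a metric $d_Y\ge d$. The \emph{cone-off} $\dot X$ is obtained by attaching each $Z(Y)$ to $X$ along $Y\times\{\rho\}$. Its metric $\dot d$ is the largest one bounded above by $d$ on $X$ and by the cone metric on each cone. Points of $X$ have depth $0$. Distinct apices are at least $2\rho$ apart, and the following hold \cite{Cou14}.
\begin{itemize}
\item[(C1)] If $x,x'\in X$ and $\dot d(x,x')<2\rho$, then $d(x,x')\le\pi\sinh(\dot d(x,x')/2)$.
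\item[(C2)] If $x\in Z(Y)$ and $\dot d(x,x')$ is less than the depth of $x$, then $x'\in Z(Y)$ and $\dot d(x,x')$ is the distance in $Z(Y)$.
\end{itemize}

\subsection{Small cancellation towers}

We now isolate what we need from small cancellation theory. Let $\delta_1$ be a universal bound for the hyperbolicity constant of the quotient space in the small cancellation theorem of \cite{Cou14}. We write $\lambda X$ for $X$ with its metric multiplied by $\lambda$.

\begin{defn}\label{defn:tower}
Let $\rho\ge3$ and $0<\lambda<1$. A \emph{$(\rho,\lambda)$-tower} is a sequence of groups $G_k$, $k\ge0$, acting properly and cocompactly on proper geodesic $\delta_1$-hyperbolic spaces $X_k$, related as follows. There is a $G_k$-invariant family $\Q_k$ of pairs $(H,Y)$, where $Y\subseteq\lambda X_k$ carries a metric $d_Y$ as above and $H=\langle h\rangle\le G_k$ is an infinite cyclic group preserving $Y$. Let $\dot X_k$ be the cone-off of $\lambda X_k$ of radius $\rho$ along these subsets, and let $K_k$ be the normal subgroup generated by the groups $H$. We require that
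\[
G_{k+1}=G_k/K_k,\qquad X_{k+1}=\dot X_k/K_k,
\]
and that the following hold.
\begin{itemize}
\item[(T1)] For each $(H,Y)\in\Q_k$ there are $\ell\ge\sinh\rho$ and $b:Y\to\RR$ such that, for all $y,y'\in Y$ and $j\in\ZZ$,
\[
\bigl|\,d_Y(y,y')-|b(y)-b(y')|\,\bigr|\le1,\qquad |b(h^jy)-b(y)-j\ell|\le1.
\]
\item[(T2)] For each $(H,Y)\in\Q_k$, the stabiliser in $K_k$ of the corresponding apex is $H$.
\item[(T3)] If $x\in\dot X_k$ is at distance at least $\rho/4$ from all apices, then $\dot d(x,gx)\ge\rho/10$ for every $g\in K_k\setminus\{1\}$.
\end{itemize}
The \emph{limit} of the tower is the direct limit of the groups $G_k$.
\end{defn}

\begin{thm}[Delzant--Gromov \cite{DG08}, Coulon \cite{Cou14}]\label{thm:tower}
Let $G$ be a non-elementary torsion-free hyperbolic group. Let $\rho$ be sufficiently large, let $\lambda_0>0$, and let $X_0$ be a Cayley graph of $G$ with sufficiently short edges. Then, for every sufficiently large odd $n$, there is a $(\rho,\lambda)$-tower with $\lambda\le\lambda_0$ which starts at $(G,X_0)$ and has limit $G/G^n$.
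\end{thm}

\begin{rem}
This is the sequence constructed in \cite{Cou14} to prove that $G/G^n$ is infinite. The pairs in $\Q_k$ are $(\langle g^n\rangle,Y_g)$, where $g$ runs over the primitive loxodromic elements of short translation length and $Y_g$ is the cylinder of $g$ with its length metric.

Properties (T2) and (T3) are conclusions of the small cancellation theorem; see also \cite[Chapter 5]{DGO17}. That theorem holds for every sufficiently large cone radius with the same $\delta_1$, so $\rho$ may be prescribed. Once $\rho$ is fixed, the rescaling factor $\lambda$ may be taken arbitrarily small for large $n$.

For (T1), the cylinder lies within $O(\lambda\delta_1)$ of a geodesic line, and $d_Y$ exceeds the ambient metric by $O(\lambda\delta_1)$. Take $b$ to be the projection to this line and $\ell$ the stable translation length of $g^n$. Both errors in (T1) are then $O(\lambda\delta_1)$. The bound on $\ell$ follows from the small cancellation hypothesis that $g^n$ moves every point by at least $\pi\sinh\rho$.
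\end{rem}

\section{The local-to-global principle}\label{sec:ltg}

This section proves Theorem~\ref{thm:D}. After rescaling the metric and changing $f$ accordingly, we may assume that $\delta=1$. Fix $o\in X$, and let $S_t$ be the sphere of radius $t$ about $o$. For each $x$ choose a geodesic from $o$ to $x$, and let $\pi_t(x)$ be its point on $S_t$, for $0\le t\le|x|$. Applying hyperbolicity to initial segments of these geodesics gives
\begin{equation}\label{eq:thin}
d(\pi_t x,\pi_t y)\le1\quad\text{whenever}\quad 0\le t\le a-d(\pi_a x,\pi_{a'}y)
\end{equation}
for some $a\le|x|$ and $a'\le|y|$.

Let $r^*$ and $D$ be the constants given by Lemma~\ref{lem:patch} for $N$, $f$ and $r=5$. Set
\[
w=\lfloor D\rfloor+1,\qquad \rho_*=D+2r^*+2w,
\]
and assume that every ball of radius $\rho_*$ in $X$ has $N$-control function $f$.

\subsection{Annuli}

\begin{lem}\label{lem:annuli}
For every $t\ge0$, the annulus $X[t]=\{x:t\le|x|\le t+w\}$ belongs to $\D_N(5,D)$.
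\end{lem}

\begin{proof}
By Lemma~\ref{lem:patch}, it suffices to show that $X[t]\in\D_N(r^*,\rho_*)$. If $t<r^*$, then $X[t]$ has diameter at most $\rho_*$. Otherwise we may assume, by induction on $\lfloor t/r^*\rfloor$, that $S_{t-r^*}\in\D_N(5,D)$. Give $x\in X[t]$ the colour of $\pi_{t-r^*}(x)$. By \eqref{eq:thin}, a monochromatic $r^*$-chain projects to a monochromatic $1$-chain. Its diameter is therefore at most $D+2(r^*+w)=\rho_*$.
\end{proof}

\subsection{Spheres}

The following is the step which saves a dimension.

\begin{prop}\label{prop:spheres}
There is $D'\ge1$, depending only on $N$ and $D$, such that every sphere $S_s$ has a colouring with $N+1$ colours satisfying:
\begin{enumerate}
\item every $3$-cell has diameter at most $D'$;
\item no set of diameter at most $3$ carries all $N+1$ colours.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R\ge9$ be a constant depending only on $N$ and $w$, to be fixed in Step IV. Put
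\[
D_1=D+2R,\qquad t=s-w-2D_1-R,\qquad u=t-D.
\]
We will take $D'=D+4+2(s-u)$, which does not depend on $s$. If $u<0$, then $S_s$ has diameter at most $D'$ and a single colour will do. So assume $u\ge0$.

\smallskip
\noindent\textbf{Step I: two complexes.}
Colour $X[t]$ as in Lemma~\ref{lem:annuli}. Let $K$ be the simplicial complex whose vertices are the $5$-cells, a set of cells being a simplex if any two of them contain points at distance at most $5$. The vertices of a simplex have distinct colours, so $\dim K\le N$.

Colour $S_s$ by pulling back under $\pi_{s-R}$ a colouring of $S_{s-R}$ given by Lemma~\ref{lem:annuli}. By \eqref{eq:thin}, its $R$-cells have diameter at most $D_1$. Form a complex $L$ from these cells in the same way, with $R$ in place of $5$. Again $\dim L\le N$, and we order the vertices of each simplex of $L$ by colour.

Choose a point $z_V$ in each vertex $V$ of $L$. For $j=0,\dots,w$, let $\tau_j(V)$ be the vertex of $K$ containing $\pi_{t+j}(z_V)$. If $V$ and $V'$ lie in a common simplex, then $d(z_V,z_{V'})\le2D_1+R$. By \eqref{eq:thin}, the projections of these two points to $S_{t+j}$ are within distance $1$. Hence $\tau_j(\sigma)\cup\tau_{j+1}(\sigma)$ is a simplex of $K$ for every simplex $\sigma$ of $L$ and every $j<w$. In other words, $\tau_0,\dots,\tau_w$ are simplicial maps $L\to K$, and consecutive ones are contiguous.

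\smallskip
\noindent\textbf{Step II: a bounded primitive.}
Fix a colouring $\chi$ of $S_u$ with $5$-cells of diameter at most $D$. Choose a point $y_C$ in each vertex $C$ of $K$, and give $C$ the \emph{label}
\[
\psi(C)=\chi(\pi_u y_C)\in\{0,\dots,N\}.
\]
This defines a simplicial map $\psi$ from $K$ to the standard simplex $\Delta^N$. Put $g=\psi\circ\tau_w$, and let $\omega$ be the integral $N$-cochain on $\Delta^N$ with value $1$ on the oriented top simplex.

Let $c$ be the $N$-cochain on $K$ which agrees with $\psi^*\omega$ on the simplices all of whose vertices meet $S_{t+w}$, and vanishes on the others. Then $\tau_w^*c=g^*\omega$. Since $w>D$, no cell meets both $S_t$ and $S_{t+w}$, so $\tau_0^*c=0$. Finally, $c$ is a cocycle because $\dim K\le N$. The prism formula for contiguous maps therefore gives
\begin{equation}\label{eq:primitive}
g^*\omega=\tau_w^*c-\tau_0^*c=d\beta,
\end{equation}
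where $d$ is the coboundary and
\[
\beta[V_0,\dots,V_{N-1}]=\sum_{j=0}^{w-1}\sum_{i=0}^{N-1}(-1)^i\,c[\tau_jV_0,\dots,\tau_jV_i,\tau_{j+1}V_i,\dots,\tau_{j+1}V_{N-1}].
\]
The cochain $\beta$ is integer valued, and $|\beta|\le Nw$.

Call a simplex $\sigma$ of $L$ \emph{full} if every label occurs among the $\psi(\tau_jV)$ with $V\in\sigma$ and $0\le j\le w$. Faces of a non-full simplex are not full. The map $g$ sends non-full simplices into $\partial\Delta^N$, and $\beta$ vanishes on non-full $(N-1)$-simplices.

\smallskip
\noindent\textbf{Step III: deforming into the boundary.}
We construct a continuous map $q:L\to\partial\Delta^N\cong S^{N-1}$ which agrees with $g$ on all non-full simplices.

On the $(N-1)$-skeleton, $g$ already takes values in $\partial\Delta^N$. Keep $g$ on the $(N-2)$-skeleton. On an $(N-1)$-simplex $\sigma$, change $g$ relative to $\partial\sigma$ by the class $-\beta(\sigma)\in\pi_{N-1}(S^{N-1})=\ZZ$, making no change if $\beta(\sigma)=0$. On the boundary of an $N$-simplex $\sigma$, the new map has degree $g^*\omega(\sigma)-d\beta(\sigma)$. This is zero by \eqref{eq:primitive}, so the map extends over $\sigma$. If $\sigma$ is not full, we use $g$ as the extension.

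Each choice can be made to depend only on the values of $g$ on the ordered vertices of the simplex, the values of $\beta$ on its faces, and whether it is full. There are finitely many possibilities for these data. Hence the restrictions of $q$ to simplices have a common modulus of continuity, depending only on $N$ and $w$.

\smallskip
\noindent\textbf{Step IV: the colouring.}
For $x\in S_s$, normalise the weights $\max\{0,R/3-d(x,V)\}$ to have sum one. This defines a point $p(x)\in L$. If $d(x,x')\le3$, then $p(x)$ and $p(x')$ lie in a common simplex, since $2R/3+3\le R$. Their $\ell^1$-distance is at most $18(N+1)/R$.

Let $F=q\circ p$, with barycentric coordinates $F_0,\dots,F_N$. Fix $R$ so large that
\[
|F_i(x)-F_i(x')|<\frac1{N+1}\quad\text{whenever}\quad d(x,x')\le3.
\]
Give $x$ a colour $i$ with $F_i(x)\ge1/(N+1)$. At every point some coordinate $F_i$ vanishes, and then the colour $i$ does not occur within distance $3$ of that point. This proves (2).

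Suppose that $x$ has colour $i$, and let $\sigma$ be the simplex containing $p(x)$ in its interior. We claim that $\psi(\tau_jV)=i$ for some $V\in\sigma$ and some $j$. If $\sigma$ is full, this holds by definition. Otherwise $q=g$ on $\sigma$, and it holds with $j=w$ because $F_i(x)>0$.

Put $C=\tau_jV$. We have $d(y_C,\pi_{t+j}z_V)\le D$ and $d(x,z_V)\le D_1+R$. By \eqref{eq:thin}, both $\pi_uy_C$ and $\pi_ux$ are within $1$ of $\pi_uz_V$. So $\pi_ux$ is within $2$ of a point of $S_u$ whose $\chi$-colour is $i$. Along a $3$-chain of colour $i$ in $S_s$, these points form a monochromatic $5$-chain in $S_u$. The original chain therefore has diameter at most $D+4+2(s-u)=D'$. This proves (1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

Let $r\ge D'$ and put $\Lambda=(2N+6)r$. We first construct a partition of $X$ into sets of diameter at most $6\Lambda$, such that every set of diameter at most $r$ meets at most $N+1$ parts.

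Colour each sphere $S_{j\Lambda}$, $j\ge0$, as in Proposition~\ref{prop:spheres}. A subset of such a sphere of diameter at most $3$ meets at most $N$ of its $3$-cells, and these have distinct colours. For $|x|\ge j\Lambda$, let $C_j(x)$ be the $3$-cell containing $\pi_{j\Lambda}(x)$. Let $C_{-1}(x)$ be a fixed extra symbol. In each cell $C\subseteq S_{j\Lambda}$ choose a point $z_C$, and put $C^-=C_{j-1}(z_C)$. If $j\ge1$ and $C=C_j(x)$, then \eqref{eq:thin} and $D'\le\Lambda$ give
\begin{equation}\label{eq:parent}
d\bigl(\pi_{(j-1)\Lambda}z_C,\ \pi_{(j-1)\Lambda}x\bigr)\le1.
\end{equation}

Let $j\Lambda\le|x|<(j+1)\Lambda$, and let $i$ be the colour of $C=C_j(x)$. Define
\[
\Phi(x)=\begin{cases}
C_{j-1}(x),&\text{if } |x|<j\Lambda+2r;\\
C^-,&\text{if } j\Lambda+2r\le|x|<j\Lambda+(2i+4)r;\\
C,&\text{if } j\Lambda+(2i+4)r\le|x|.
\end{cases}
\]
The parts are the fibres of $\Phi$. If $\Phi(x)$ is a cell of $S_{j\Lambda}$, then $j\Lambda\le|x|<(j+2)\Lambda$, and by \eqref{eq:parent} the point $\pi_{j\Lambda}(x)$ is within $1$ of that cell. So the fibre has diameter at most $D'+2+4\Lambda\le6\Lambda$. The fibre over the extra symbol has diameter at most $2\Lambda$.

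Let $B\subseteq X$ have diameter at most $r$. For some $j\ge0$, one of the following cases occurs.

\smallskip
\noindent\textbf{Case I.} \emph{All $x\in B$ satisfy $j\Lambda-2r\le|x|<j\Lambda+4r$.}
Then $\Phi(x)$ is $C_{j-1}(x)$ or $C_j(x)^-$. If $j=0$, there is only one value. Otherwise, \eqref{eq:thin} and \eqref{eq:parent} show that all values are cells meeting one subset of $S_{(j-1)\Lambda}$ of diameter at most $3$. So there are at most $N$ of them.

\smallskip
\noindent\textbf{Case II.} \emph{All $x\in B$ satisfy $j\Lambda+2r\le|x|<(j+1)\Lambda$.}
By \eqref{eq:thin}, $C_j$ takes at most $N$ values on $B$, and they have distinct colours. The thresholds $j\Lambda+(2i+4)r$ are $2r$ apart, so $B$ has points on both sides of at most one of them. Thus at most one value of $C_j$ gives rise to two values of $\Phi$, and there are at most $N+1$ in total.

\smallskip
Now apply this construction with $2(N+1)r$ in place of $r$, and use Lemma~\ref{lem:mult}. We obtain $X\in\D_N(r,Ar)$ for all $r\ge D'$, where
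\[
A=12(N+1)(2N+6)+2N.\eqno\qed
\]

\section{The dimension of the approximating spaces}\label{sec:cones}

Fix $N\ge2$, let $A=A(N)$, and consider one step of a $(\rho,\lambda)$-tower. In this section a control function is called \emph{universal} if it depends only on $N$. In particular, it does not depend on $\rho$, $\lambda$ or $k$.

\begin{lem}\label{lem:cone}
The cones $Z(Y)$ with $(H,Y)\in\Q_k$ have a universal $N$-control function $f_1$.
\end{lem}

\begin{proof}
Consider the map $Z(Y)\to Z(\RR)$ given by $(y,t)\mapsto(b(y),t)$. By (T1), it changes the angle in \eqref{eq:cone} by at most $1/\sinh\rho$, and hence changes distances by at most $1$. So it suffices to treat $Z(\RR)$.

Divide $Z(\RR)$ into the sectors lying over the intervals $[i\sinh\rho,(i+1)\sinh\rho]$, $i\in\ZZ$. Each sector is isometric to a subset of the hyperbolic plane, which has asymptotic dimension $2\le N$. Suppose that two points lie in different sectors of the same parity, at distance at least $a$ from the apex. By \eqref{eq:cone}, their distance $d$ satisfies $\cosh d\ge(1-\cos1)\cosh^2a$. Given $r$, choose $a$, depending only on $r$, so that this forces $d>r$. Outside the $a$-ball about the apex, the sectors of one parity can then be coloured independently. Lemma~\ref{lem:union} allows us to add the ball, and then to combine the two parities.
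\end{proof}

\begin{lem}\label{lem:coneoff}
Suppose that $\lambda X_k\in\D_N(r,Ar)$ for all $r\ge1$. Then the subsets of $\dot X_k$ of diameter at most $2\rho$ have a universal $N$-control function.
\end{lem}

\begin{proof}
Let $U$ be such a subset and let $r\ge1$. Let $U_1$ consist of its points of depth greater than $r$, and put $U_2=U\setminus U_1$. By (C2), an $r$-chain in $U_1$ lies in a single cone and is an $r$-chain for the cone metric. Hence $U_1\in\D_N(r,f_1(r))$.

Put $r'=f_1(r)+2r$ and $s=\pi\sinh(r'/2+r)$. We claim that
\[
U_2\in\D_N(r',As+r'+2r).
\]
If $r'+2r\ge2\rho$, this follows from the bound on the diameter of $U$. Otherwise, project $U_2$ radially to $\lambda X_k$, which moves points by at most $r$. By (C1), an $r'$-chain in $U_2$ projects to an $s$-chain for the metric of $\lambda X_k$. Pulling back a colouring which witnesses $\lambda X_k\in\D_N(s,As)$ proves the claim. Now apply Lemma~\ref{lem:union}.
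\end{proof}

\begin{lem}\label{lem:local}
Suppose that $\lambda X_k\in\D_N(r,Ar)$ for all $r\ge1$. Then the open balls of radius $\rho/40$ in $X_{k+1}$ have a universal $N$-control function $f_2$.
\end{lem}

\begin{proof}
Such a ball is the image of an open ball $B$ of radius $\rho/40$ about some $x\in\dot X_k$. Suppose first that $x$ is at distance at least $\rho/4$ from all apices. For $y,y'\in B$ and $g\in K_k\setminus\{1\}$, property (T3) gives
\[
\dot d(y,gy')\ge\rho/10-\rho/20\ge\dot d(y,y').
\]
So $B$ maps isometrically, and Lemma~\ref{lem:coneoff} applies.

Otherwise, $B$ lies in the open ball $Z'$ of radius $3\rho/10$ about the apex of some $(H,Y)\in\Q_k$. By (C2), $\dot d$ agrees with the cone metric on $Z'$. By (T2), elements of $K_k\setminus H$ move the apex by at least $2\rho$. Hence the image of $Z'$ in $X_{k+1}$ is isometric to $Z'/H$.

With the notation of (T1), put
\[
Y_i=b^{-1}\bigl([i\ell/4,(i+1)\ell/4]\bigr)\quad\text{for}\quad i=-1,\dots,4.
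\]
Since $\ell\ge\sinh3>6$, every $H$-orbit in $Y$ meets one of these six sets. For $y,y'\in Y_i$ and $j\ne0$, we have
\[
d_Y(y,h^jy')\ge3\ell/4-2\ge\ell/4+1\ge d_Y(y,y').
\]
The distance in \eqref{eq:cone} is non-decreasing in $d_Y$, so the part of $Z'$ lying over $Y_i$ maps isometrically into $Z'/H$. Thus $Z'/H$ is a union of six sets isometric to subsets of $Z(Y)$. We conclude by Lemmas~\ref{lem:cone} and~\ref{lem:union}.
\end{proof}

From now on, $\rho_*$ and $r_0$ denote the constants given by Theorem~\ref{thm:D} for $\delta_1$ and $f_2$. They depend only on $N$.

\begin{prop}\label{prop:uniform}
Consider a $(\rho,\lambda)$-tower with $\rho>40\rho_*$ and $\lambda\le1/r_0$. If $X_0\in\D_N(r,Ar)$ for all $r\ge r_0$, then the same holds for every $X_k$.
\end{prop}

\begin{proof}
Suppose that it holds for $X_k$. Since $\lambda r_0\le1$, we have $\lambda X_k\in\D_N(r,Ar)$ for all $r\ge1$. By Lemma~\ref{lem:local}, every ball of radius $\rho_*$ in $X_{k+1}$ has $N$-control function $f_2$. As $X_{k+1}$ is $\delta_1$-hyperbolic, Theorem~\ref{thm:D} gives the statement for $X_{k+1}$.
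\end{proof}

\section{Passing to the limit}\label{sec:limit}

Keep the notation of Section~\ref{sec:cones}. Put $f(s)=A\max\{s,r_0\}$, and let $r^*$ and $D^*$ now be the constants given by Lemma~\ref{lem:patch} for $N$, this function $f$, and $r=1$. They too depend only on $N$. Theorem~\ref{thm:B} will follow from a statement about arbitrary towers.

\begin{thm}\label{thm:limit}
Consider a $(\rho,\lambda)$-tower with
\[
\rho>\max\{40\rho_*,\,20D^*+30\}\quad\text{and}\quad\lambda\le\min\{1/r_0,\,1/r^*\}.
\]
If $X_0\in\D_N(r,Ar)$ for all $r\ge r_0$, then the limit $\Gamma$ of the tower satisfies $\asdim\Gamma\le N$.
\end{thm}

Choose $x_0\in X_0$, and let $x_{k+1}$ be the image of $x_k$ under $X_k\to\dot X_k\to X_{k+1}$. The orbits of $x_k$ in $X_k$ and in $\dot X_k$ define left-invariant pseudometrics $d_k$ and $\dot d_k$ on $G_k$. We have $\dot d_k\le\lambda d_k$, and $d_{k+1}$ is the quotient pseudometric of $\dot d_k$.

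Let $\bar d_k$ be the quotient pseudometric of $d_k$ on $\Gamma$. Since $G_k$ acts properly, the infimum defining $\bar d_k$ is attained, and $\bar d_k$-balls are finite. Moreover, $\bar d_{k+1}\le\lambda\bar d_k$. The next lemma says that a set which is small at one level lifts to the previous level.

\begin{lem}\label{lem:lift}
Let $V\subseteq\Gamma$ have $\bar d_{k+1}$-diameter at most $D^*$. Then there is a section $\sigma:V\to G_k$ such that
\[
d_k(\sigma(a),\sigma(b))=\bar d_k(a,b)\quad\text{whenever}\quad\bar d_k(a,b)\le r^*.
\]
\end{lem}

\begin{proof}
First let $g\ne1$ lie in the kernel of $G_k\to\Gamma$. Let $i\ge k$ be the last index for which its image $g_i\in G_i$ is non-trivial, so that $g_i\in K_i$. The point $x_i$ is at distance at least $\rho$ from the apices of $\dot X_i$. By (T3),
\begin{equation}\label{eq:systole}
\dot d_k(1,g)\ge\dot d_i(1,g_i)\ge\rho/10.
\end{equation}

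Fix a point of $V$ and a lift $e\in G_k$ of it. Since $\bar d_{k+1}$ is the quotient pseudometric of $\dot d_k$, every $a\in V$ has a lift $\sigma(a)$ with $\dot d_k(e,\sigma(a))\le D^*+1$. Suppose that $\bar d_k(a,b)\le r^*$, and choose a lift $b'$ of $b$ with $d_k(\sigma(a),b')=\bar d_k(a,b)$. Then $\dot d_k(\sigma(a),b')\le\lambda r^*\le1$, so
\[
\dot d_k(b',\sigma(b))\le2D^*+3<\rho/10.
\]
By \eqref{eq:systole}, we have $b'=\sigma(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Proposition~\ref{prop:uniform}, $f$ is an $N$-control function for every $X_k$, and hence for every $(G_k,d_k)$. Let $U\subseteq\Gamma$ be finite. We show by downward induction on $k$ that
\begin{equation}\label{eq:down}
(U,\bar d_k)\in\D_N(1,D^*)\quad\text{for every}\quad k\ge0.
\end{equation}
For large $k$ this holds because the $\bar d_k$-diameter of $U$ tends to zero.

Take a colouring which witnesses \eqref{eq:down} for $k+1$, and let $V$ be one of its $r^*$-cells with respect to $\bar d_k$. Since $\bar d_{k+1}\le\bar d_k/r^*$, the set $V$ lies in a $1$-cell with respect to $\bar d_{k+1}$. So its $\bar d_{k+1}$-diameter is at most $D^*$, and Lemma~\ref{lem:lift} provides a section $\sigma:V\to G_k$.

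For $1\le s\le r^*$, the section takes $s$-chains for $\bar d_k$ to $s$-chains for $d_k$. Also $\bar d_k(a,b)\le d_k(\sigma(a),\sigma(b))$ for all $a,b\in V$. Pulling back colourings of $G_k$, we obtain $(V,\bar d_k)\in\D_N(s,f(s))$ for all such $s$. Lemma~\ref{lem:patch} now gives \eqref{eq:down} for $k$.

By compactness, $(\Gamma,\bar d_k)\in\D_N(1,D^*)$ for every $k$. Fix a word metric on $\Gamma$ and let $R\ge1$. Choose $k$ so large that $\bar d_k(1,\gamma)\le1$ for all $\gamma$ of word length at most $R$. In the corresponding colouring, every monochromatic $R$-chain for the word metric has $\bar d_k$-diameter at most $D^*$. The set $\{\gamma:\bar d_k(1,\gamma)\le D^*\}$ is finite, so these chains are uniformly bounded in the word metric. Thus $\asdim\Gamma\le N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $N=\max\{2,\asdim G\}$, and choose $\rho$ large enough for Theorems~\ref{thm:tower} and~\ref{thm:limit}. A Cayley graph of $G$ is hyperbolic and has an $N$-control function. By Theorem~\ref{thm:D}, it belongs to $\D_N(r,Ar)$ for all sufficiently large $r$. After shortening its edges, we obtain a space $X_0$ for which this holds for all $r\ge r_0$, and to which Theorem~\ref{thm:tower} applies. Take $\lambda_0=\min\{1/r_0,1/r^*\}$ in that theorem. For every sufficiently large odd $n$, we obtain a tower with limit $G/G^n$ which satisfies the hypotheses of Theorem~\ref{thm:limit}.
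\end{proof}

\section{Free Burnside groups}\label{sec:burnside}

\subsection{The lower bound}

We use the following consequence of the asphericity of Ol'shanskii's presentation.

\begin{thm}[{\cite[Chapter 6 and \S31]{Ols91}}]\label{thm:relmod}
For sufficiently large odd $n$, the group $\Gamma=B(2,n)$ has a presentation $\langle a,b\mid v^n,\ v\in\mathcal P\rangle$ with the following properties. The set $\mathcal P$ of periods contains $a$, $b$ and $ab$, and each period has order $n$ in $\Gamma$. The relation module is $\bigoplus_{v\in\mathcal P}\ZZ[\Gamma/\langle v\rangle]$, where the summand indexed by $v$ is generated by the class of $v^n$.
\end{thm}

The relation module is the group of integral $1$-cycles of the Cayley graph. For each $v\in\mathcal P$ and each coset $g\langle v\rangle$, attach one \emph{face} of \emph{type} $v$ along the loop labelled $v^n$ at $g$. The theorem then says that every $1$-cycle is the boundary of a unique finite integral combination of faces.

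\begin{prop}\label{prop:lower}
For sufficiently large odd $n$, we have $\asdim B(2,n)\ge2$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the set of faces of types $a$, $b$ and $ab$. Put $\varepsilon(F)=1$ for the first two types and $\varepsilon(F)=-1$ for the third. Every edge occurs exactly once in a face of type $a$ or $b$, and exactly once in a face of type $ab$, both times with positive orientation. Each face in $\mathcal F$ has diameter at most $n$.

Suppose that $\Gamma\in\D_1(2n,D)$ for some $D$, and fix a witnessing colouring. Choose a vertex on each face in $\mathcal F$, and assign the face to the $2n$-cell containing that vertex. Two faces which share a vertex are assigned either to the same cell or to cells of different colours. For a cell $W$, let $\Sigma_W$ be the finite sum of $\varepsilon(F)F$ over the faces assigned to $W$.

Below, $U$ ranges over the cells of colour $0$ and $V$ over those of colour $1$. Let $z_{UV}$ be the part of $\partial\Sigma_U$ carried by the edges whose other face is assigned to $V$. Then
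\[
\partial\Sigma_U=\sum_Vz_{UV}\quad\text{and}\quad\partial\Sigma_V=-\sum_Uz_{UV}.
\]
At a given vertex, at most one of the chains $z_{UV}$ has an incident edge. Since $\partial\Sigma_U$ is a cycle, so is each $z_{UV}$. Let $y_{UV}$ be the unique finite combination of faces with boundary $z_{UV}$. By uniqueness,
\begin{equation}\label{eq:fill}
\Sigma_U=\sum_Vy_{UV}\quad\text{and}\quad\Sigma_V=-\sum_Uy_{UV}.
\end{equation}

The cycles $z_{UV}$ have coefficients in $\{0,\pm1\}$ and pairwise disjoint supports of diameter at most $D+2n$. There are therefore only finitely many of them up to translation, and the same is true of the $y_{UV}$. Since faces have finite stabilisers, each face occurs in only finitely many $y_{UV}$. We may thus add the identities \eqref{eq:fill} over all cells, coefficient by coefficient. This gives $\sum_{F\in\mathcal F}\varepsilon(F)F=0$, a contradiction.
\end{proof}

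\begin{proof}[Proof of Theorem~\ref{thm:A}]
Theorem~\ref{thm:B} for $G=F_2$ and Proposition~\ref{prop:lower} give $\asdim B(2,n)=2$ for all sufficiently large odd $n$. The group $B(2,n)$ is a retract of $B(m,n)$. Conversely, $B(m,n)$ embeds in $B(2,n)$ for every $m$ and every odd $n\ge665$, by \v{S}irvanjan's theorem \cite{Sir76}. Asymptotic dimension does not increase on passing to subgroups, so $\asdim B(m,n)=2$.
\end{proof}

\subsection{Application: Roe algebras and assembly maps}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Finite asymptotic dimension implies Property A \cite{HR00}. This in turn implies coarse embeddability \cite{Yu00} and exactness of the reduced $C^*$-algebra \cite{Oza00}, which proves (1). Part (2) follows from \cite{Yu00} and \cite{Hig00}. In (3), the two algebras coincide for spaces of finite asymptotic dimension by \cite{ST19}, and ghost operators are compact under Property A \cite{RW14}.
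\end{proof}

\begin{rem}
In the terminology of \cite{LZZ26}, it follows that these groups admit no escaping quasi-local coupling and have the operator norm state localisation property with uniformly finite rank. Our method is not equivariant, and it does not decide whether $B(m,n)$ has the Haagerup property.
\end{rem}

\end{document}
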